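\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{leftmargin=*,itemsep=0.3em,topsep=0.3em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\bD}{\overline D}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

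\title[Holomorphicity of complete stable surfaces]{Holomorphicity of complete stable minimal surfaces\\ in curved symmetric four-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 58E12, 53C55}

\begin{document}
\begin{abstract}
We prove that every complete stable minimal surface immersed in $\CP^2$ is a complex curve. Nothing is assumed about topology, orientability, conformal type or area growth. In $S^2\times S^2$ and $S^2\times\R^2$ such a surface is complex for one of the two product structures, and in $S^4$ and $S^3\times\R$ there are none. Thus the Lawson--Simons description of stable surfaces holds without compactness in every nonflat simply connected symmetric four-space of nonnegative curvature. Nonexistence also holds for every metric of positive scalar curvature conformal to the round $S^4$; for closed surfaces this removes an earlier pinching hypothesis. The proofs derive from stability two estimates for the Cauchy--Riemann operator on a Serre dual pair of line bundles, and show that they are incompatible.
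\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Complex curves in a K\"ahler manifold are stable minimal surfaces, and in positive curvature one hopes for a converse. Simons~\cite{Simons} proved that a round sphere has no closed stable minimal submanifolds. Lawson--Simons~\cite{LS} proved that those of $\CP^n$ are complex. Both arguments sum the second variation over a finite-dimensional space of ambient vector fields, and both need compactness.

We consider minimal immersions
$$
u:\Sigma\longrightarrow (M^4,g)
$$
of a connected surface without boundary. We call $u$ \emph{complete} if $u^*g$ is complete, and \emph{stable} if the second variation of area is nonnegative on compactly supported normal fields. The surface may be nonorientable or of infinite topological type, and $u$ need not be proper.

\begin{maintheorem}\label{thm:A}
Let $u:\Sigma\to\CP^2$ be a complete stable minimal immersion for the Fubini--Study metric. Then $\Sigma$ is orientable, and $u$ is holomorphic for one of its two orientations.
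\end{maintheorem}

Cutting off the Lawson--Simons fields proves this for parabolic surfaces. In general it gives only a lower bound for the Dirichlet integral, which a hyperbolic surface can satisfy with room to spare. Parabolicity cannot be deduced from stability either, because every covering of a smooth plane curve is stable. See Section~\ref{sec:examples}.

This is a difference from codimension one. There stability controls the conformal type, as in the theorem of Fischer-Colbrie--Schoen~\cite{FCS}; Ros~\cite{Ros} treated one-sided surfaces. In codimension two, Micallef~\cite{Micallef} proved that complete oriented \emph{parabolic} stable surfaces in $\R^4$ are holomorphic. For recent Euclidean results under hypotheses on growth, genus or conformal type, see \cite{CM,ERM,LW,ST}.

\begin{maintheorem}\label{thm:B}
Let $M=M_1\times M_2$, where $M_1$ is a round two-sphere and $M_2$ is a round two-sphere of any radius or the Euclidean plane. Let $u:\Sigma\to M$ be a complete stable minimal immersion. Then $\Sigma$ is orientable, and for a suitable orientation $u$ is holomorphic with respect to $J=(J_1,J_2)$ or $J'=(J_1,-J_2)$.
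\end{maintheorem}

For closed surfaces Theorem~\ref{thm:B} is due to Torralbo--Urbano~\cite{TU}. Our third result needs no ambient symmetry. We write $s$ for the scalar curvature of $M$.

\begin{maintheorem}\label{thm:C}
\begin{enumerate}[label=(\roman*)]
\item Let $M^4$ be simply connected and locally conformally flat with $s\ge0$. If $u:\Sigma\to M$ is a complete stable minimal immersion with relatively compact image, then $s\circ u\equiv0$. In particular, a metric of positive scalar curvature conformal to the round $S^4$ admits no complete stable minimal surface.
\item There is no complete stable minimal surface in $S^3\times\R$.
\end{enumerate}
\end{maintheorem}

The Lawson--Simons conjecture predicts that a simply connected, strictly $\frac14$-pinched closed manifold has no closed stable minimal submanifolds. Franz--Trinca~\cite{FT} proved cases of it for conformally round spheres under a stronger pinching of the sectional curvature. For surfaces in conformally round four-spheres, part~(i) proves the conjecture with pinching replaced by $s>0$.

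Up to scaling the factors, the nonflat simply connected symmetric four-spaces of nonnegative curvature are $S^4$, $\CP^2$, $S^2\times S^2$, $S^2\times\R^2$ and $S^3\times\R$. Together with Wirtinger's inequality, the three theorems therefore give the following.

\begin{maincorollary}\label{cor:D}
In a nonflat simply connected symmetric four-space of nonnegative curvature, a complete minimal surface is stable if and only if it is holomorphic for a parallel orthogonal complex structure.
\end{maincorollary}

Holomorphicity in K\"ahler surfaces has been approached in two ways. One uses stability, following Siu--Yau~\cite{SY}; see Micallef--Wolfson~\cite{MW}, Arezzo~\cite{Arezzo} and, for disks with Lagrangian boundary, Chen--Fraser~\cite{CF}. The other uses the K\"ahler angle and complex points; see Chern--Wolfson~\cite{CW}. Our starting point is the paper of Chen~\cite{Chen}, who followed the second route for compact surfaces with free boundary on a minimal Lagrangian in a K\"ahler--Einstein surface, under a sign condition on the cosine of the K\"ahler angle. We use his splitting of $u^*T^{1,0}M$ into two line bundles, and we assume stability in place of the sign condition. Our theorems concern surfaces without boundary. We do not prove a free-boundary version, and the most direct one is false (Section~\ref{subsec:free}).

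The proofs have a common plan. We test stability with normal fields $S\xi_i$, where $S$ is an arbitrary section of a line bundle and the $\xi_i$ come from the ambient geometry. This gives $\bar\partial$-estimates on two line bundles $F,F'$ whose product is the canonical bundle of the surface. The estimate on $F$ produces a meromorphic section of $F'$ with one simple pole, square integrable away from the pole. For the estimate on $F'$ we choose $\xi_i$ that vanish at that point. The meromorphic section then becomes an admissible test section and violates the estimate.

The use of isotropic normal fields, and of ambient fields projected onto them, comes from \cite{Micallef,MW}. The existence step is H\"ormander's duality argument~\cite{Hormander}. The new ingredients are the pairing of the two estimates and the multipliers that cancel the pole.

Section~\ref{sec:second} derives the estimates from the second variation. Section~\ref{sec:duality} shows that a dual pair of them is impossible. Section~\ref{sec:rigidity} constructs the multipliers and proves the theorems. Section~\ref{sec:examples} contains examples.

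\section{Second variation and multipliers}\label{sec:second}

Throughout Sections~2--4, $M^4$ is oriented and $u:\Sigma\to M$ is a stable minimal immersion. If $\Sigma$ is orientable, we orient it and put $\hS=\Sigma$. Otherwise $\hS$ is the connected oriented double cover, with deck transformation $\sigma$. Stability is assumed on $\Sigma$ only. Integrals are over $\hS$ unless indicated.

\subsection{Line bundles}
All line bundles on $\hS$ carry a Hermitian metric and a unitary connection, and isomorphisms preserve both. Subbundles carry the projected connection, and $F^{-1}=\overline F$. If a bundle is an orthogonal sum of lines, its determinant is their tensor product. Hermitian products $\langle\cdot,\cdot\rangle$ are linear in the first slot.

For a local positive orthonormal frame $e_1,e_2$ of $\hS$, put
$$
D=\nabla_{e_1}+i\nabla_{e_2},\qquad \bD=\nabla_{e_1}-i\nabla_{e_2},\qquad \tau=\tfrac1{\sqrt2}(e_1-ie_2).
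$$
The equation $Dv=0$ defines the holomorphic structure of each bundle. We represent sections by their coefficients in unitary frames, with $D$ and $\bD$ always covariant. Let $T=\C\tau$, and let $K=T^{-1}$ be the canonical bundle. Minimality says that $T$ is a holomorphic subbundle of $u^*TM\otimes\C$.

Define the curvature $k_F$ of a line bundle by $R^F(e_1,e_2)=-ik_F$, so that $k_T$ is the Gauss curvature. Integration by parts gives
\begin{equation}\label{eq:bochner}
\int|\nabla v|^2=\int|Dv|^2+k_F|v|^2,\qquad v\in\Gamma_c(F).
\end{equation}
If $\xi\in\Gamma(F\otimes\C^m)$ satisfies $\langle D\xi,\xi\rangle=0$, then
\begin{equation}\label{eq:laplace}
\Delta|\xi|^2=|\bD\xi|^2-|D\xi|^2-2k_F|\xi|^2 .
\end{equation}
Indeed, $\bD|\xi|^2=\langle\bD\xi,\xi\rangle$. At the center of a geodesic frame we thus have $\Delta|\xi|^2=\langle D\bD\xi,\xi\rangle+|\bD\xi|^2$ and $0=\langle\bD D\xi,\xi\rangle+|D\xi|^2$, while $D\bD-\bD D=-2k_F$.

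\subsection{Isotropic normal fields}
Extend the second variation to complex normal fields on $\Sigma$ as the Hermitian form
$$
Q(w)=\int_\Sigma|\nabla^\perp w|^2-\langle\cA w,w\rangle=Q(\operatorname{Re}w)+Q(\operatorname{Im}w).
$$
Here $\cA$ is a real symmetric endomorphism of the normal bundle, with trace $|\mathrm{II}|^2+\sum\sec(e_i,\nu_j)$ for a normal orthonormal frame $\nu_1,\nu_2$. Over $\hS$ the complexified normal bundle is the orthogonal sum of two parallel isotropic lines. They are conjugate, and $\sigma$ exchanges them. Let $\cN$ be either one.

A unit vector $n\in\cN$ has $\langle\cA n,n\rangle=\frac12\tr\cA$. By the Gauss equation this equals $\kappa-k_T$, where
$$
\kappa=\tfrac12\bigl(\Ric(e_1,e_1)+\Ric(e_2,e_2)\bigr).
$$
Hence \eqref{eq:bochner} gives, for $v\in\Gamma_c(\cN)$,
\begin{equation}\label{eq:H}
H(v):=\int|\nabla^\perp v|^2-\langle\cA v,v\rangle=\int|Dv|^2-V_\cN|v|^2,\qquad V_\cN=\kappa-k_{T\otimes\cN}.
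\end{equation}
This is the averaged second variation of \cite{MW}.

\begin{lemma}\label{lem:multiplier}
Suppose $\cN\cong F\otimes G$. Let $\xi=(\xi_1,\dots,\xi_m)$ be a smooth section of $G\otimes\C^m$ such that
\begin{enumerate}[label=(\alph*)]
\item $\langle D\xi,\xi\rangle=0$;
\item if $\Sigma$ is nonorientable, the coefficient vectors $\xi(x),\xi(\sigma x)\in\C^m$ are orthogonal for every $x\in\hS$.
\end{enumerate}
Then
\begin{equation}\label{eq:multiplier}
\int|\xi|^2|DS|^2\ge\int\bigl(V_\cN|\xi|^2-|D\xi|^2\bigr)|S|^2\qquad\text{for all }S\in\Gamma_c(F).
\end{equation}
\end{lemma}

Condition (b) is independent of the frames chosen at $x$ and $\sigma x$.

\begin{proof}
Put $v_i=S\xi_i$. By (a), $\sum_i|Dv_i|^2=|\xi|^2|DS|^2+|D\xi|^2|S|^2$. So it suffices to show $\sum_iH(v_i)\ge0$. If $\Sigma$ is orientable, then $H(v_i)=Q(v_i)\ge0$.

Otherwise, $w_i=v_i(x)+v_i(\sigma x)$ is a complex normal field on $\Sigma$. Its two summands lie in orthogonal parallel lines, so
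$$
0\le Q(w_i)=H(v_i)-\int\langle\cA v_i(x),v_i(\sigma x)\rangle .
$$
The sum over $i$ of the last integrand is a multiple of $\langle\xi(x),\xi(\sigma x)\rangle$, and so it vanishes by (b).
\end{proof}

\subsection{K\"ahler surfaces}\label{subsec:kahler}
Let $M$ be K\"ahler and put $E=u^*T^{1,0}M$. The projections of $T$ to $E$ and to $\overline E$ are holomorphic bundle maps. Suppose that $u$ is neither holomorphic nor antiholomorphic on $\hS$. Then both maps have isolated zeros, and their images extend to holomorphic line subbundles $K_\Phi\subset E$ and $K_\Psi\subset\overline E$. Since $\tau$ is isotropic, there is an orthogonal splitting
$$
E=K_\Phi\oplus\overline{K_\Psi},
$$
as in \cite{Chen}. Choose unit sections $f$ of $K_\Phi$ and $f'$ of $\overline{K_\Psi}$, and write
\begin{equation}\label{eq:tau}
\tau=\phi f+\psi\overline{f'},\qquad a=|\phi|^2,\quad b=|\psi|^2,\quad a+b=1.
\end{equation}
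Then $\phi$ and $\psi$ are holomorphic sections of $A=K\otimes K_\Phi$ and $B=K\otimes K_\Psi$. The cosine of the K\"ahler angle is $a-b$, and $ab>0$ off a discrete set.

The bundle $K_\Phi\oplus K_\Psi$ is isotropic and contains $T$. The orthogonal complement of $T$ in it is therefore an isotropic normal line, which we call $\cN'$. Let $\cN$ be its conjugate. Taking determinants, we obtain
\begin{equation}\label{eq:normals}
T\otimes\cN'\cong K_\Phi\otimes K_\Psi,\qquad T\otimes\cN\cong A^{-1}\otimes B^{-1},\qquad A\otimes B^{-1}\cong\det E .
\end{equation}

\begin{lemma}\label{lem:kahler}
Let $\Theta,\Theta'$ be line bundles on $M$ with $\Theta\otimes\Theta'^{-1}\cong\det T^{1,0}M$. Let $X,Y$ be sections over $M$ of $\Theta\otimes\C^m$ and $\Theta'\otimes\C^m$ with $|X|^2=|Y|^2=\rho$ and $\langle X,Y\rangle=0$. Suppose that along $u$ the vector
$$
\eta=\bar\phi\,DX+\bar\psi\,DY
$$
is orthogonal to $X$ and to $Y$. Put $F=K\otimes B^{-1}\otimes\Theta^{-1}$. Then
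\begin{equation}\label{eq:kahler}
\int\rho|DS|^2\ge\int\bigl(s\,ab\,\rho-|\eta|^2\bigr)|S|^2\qquad\text{for all }S\in\Gamma_c(F).
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} \emph{The potential.} Applying $D$ to $a+b=1$ gives $\phi D\bar\phi+\psi D\bar\psi=0$. Hence
$$
(D\bar\phi,D\bar\psi)=\beta\,(\psi,-\phi)
$$
for a local function $\beta$. Apply \eqref{eq:laplace} to $\phi$ and $\psi$ and add the results. This gives
$$
|\beta|^2=2(ak_A+bk_B)=k_A+k_B+(a-b)(k_A-k_B).
$$
Put $R=\Ric(f,\bar f)$ and $R'=\Ric(f',\overline{f'})$, so that $R+R'=s/2$. By \eqref{eq:tau} and \eqref{eq:normals},
$$
\kappa=aR+bR',\qquad k_A-k_B=k_{\det E}=\Ric(Je_1,e_2)=aR-bR'.
$$
Therefore
$$
V_\cN=\kappa+k_A+k_B=|\beta|^2+aR+bR'-(a-b)(aR-bR')=|\beta|^2+s\,ab .
$$

{\bf Step 2.} \emph{The multiplier.} Let $G=A^{-1}\otimes\Theta\cong B^{-1}\otimes\Theta'$. Then $\cN\cong F\otimes G$. Use frames of $\Theta,\Theta'$ whose quotient is $f\wedge f'$, and put
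$$
\xi=\bar\phi X+\bar\psi Y,\qquad \xi^*=\psi X-\phi Y .
$$
We have $D\xi=\beta\xi^*+\eta$. The vectors $\xi,\xi^*,\eta$ are mutually orthogonal, and $|\xi|^2=|\xi^*|^2=\rho$. Thus condition (a) of Lemma~\ref{lem:multiplier} holds, and $|D\xi|^2=|\beta|^2\rho+|\eta|^2$.

Reversing the orientation replaces $\tau$ by $\bar\tau$. We may then replace $(f,f')$ by $(f',-f)$, which preserves $f\wedge f'$ and replaces $(\phi,\psi)$ by $(\bar\psi,-\bar\phi)$. So $\xi(\sigma x)=\xi^*(x)$, and (b) holds. Now \eqref{eq:multiplier} is \eqref{eq:kahler}.
\end{proof}

\section{A duality principle}\label{sec:duality}

The next statement is intrinsic to $\hS$. It is the only place where completeness enters.

\begin{proposition}\label{prop:duality}
Let $\hS$ be a connected complete oriented Riemannian surface, and let $F,F'$ be line bundles with $F\otimes F'\cong K$. Let $p\in\hS$, and let $\rho,W,W'$ be continuous nonnegative functions with
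$$
W(p)>0,\qquad \rho\le C\dist(p,\cdot)^2 .
$$
Suppose that
\begin{align}
\int|DS|^2&\ge\int W|S|^2&&\text{for all }S\in\Gamma_c(F),\label{eq:one}\\
\int\rho|DS'|^2&\ge\int W'|S'|^2&&\text{for all }S'\in\Gamma_c(F').\label{eq:two}
\end{align}
Then $W'\equiv0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{A section with one pole.} Choose a coordinate disk $U$ about $p$ on which $W\ge c>0$. Let $z$ be a holomorphic coordinate on $U$ with $z(p)=0$, and let $e$ be a holomorphic frame of $F'$ over $U$. Take $\chi\in C_c^\infty(U)$ equal to one near $p$, and put
$$
\zeta_0=\frac{\chi}{z}\,e,\qquad \theta=\frac{\bar\partial\chi}{z}\,e .
$$
Then $\theta$ is a smooth $F'$-valued $(0,1)$-form with compact support in $U$, and $\bar\partial\zeta_0=\theta$ away from $p$.

For $S\in\Gamma_c(F)$ the product $S\theta$ is a $K$-valued $(0,1)$-form, that is, a two-form. By \eqref{eq:one},
$$
\Bigl|\int S\theta\Bigr|\le C_1\|S\|_{L^2(U)}\le C_2\|\bar\partial S\|_{L^2}.
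$$
So $\bar\partial S\mapsto\int S\theta$ is a well-defined bounded functional on a subspace of the $L^2$ forms of type $(0,1)$ with values in $F$. The pairing $F\otimes F'\cong K$ identifies the dual of that Hilbert space with $L^2(F')$. Hence there is $h\in L^2(F')$ with
$$
\int S\theta=-\int(\bar\partial S)\,h\qquad\text{for all }S\in\Gamma_c(F).
$$
This says that $\bar\partial h=\theta$ weakly, so $h$ is smooth. The section $\zeta=\zeta_0-h$ of $F'$ is holomorphic on $\hS\setminus\{p\}$, has a simple pole at $p$, and is square integrable outside $U$.

{\bf Step 2.} \emph{Testing with $\zeta$.} Let $r=\dist(p,\cdot)$. By approximation, \eqref{eq:two} applies to $\varphi\zeta$ for every Lipschitz function $\varphi$ with compact support in $\hS\setminus\{p\}$. It gives
\begin{equation}\label{eq:cutoff}
\int W'\varphi^2|\zeta|^2\le\int\rho|\zeta|^2|\nabla\varphi|^2 .
\end{equation}
For small $\varepsilon$ and large $\Lambda$, let $\varphi$ vanish for $r\le\varepsilon^2$ and for $r\ge2\Lambda$, and equal one for $\varepsilon\le r\le\Lambda$. Interpolate linearly in $\log r$ on the inner annulus and linearly in $r$ on the outer one. The support is compact by completeness.

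The function $\rho|\zeta|^2$ is bounded near $p$. So the inner annulus contributes $O(1/|\log\varepsilon|)$ to the right side of \eqref{eq:cutoff}. On the outer annulus $\rho|\nabla\varphi|^2\le4C$, so its contribution is at most $4C\int_{r\ge\Lambda}|\zeta|^2$. Letting $\varepsilon\to0$ and $\Lambda\to\infty$, we obtain $\int W'|\zeta|^2=0$. The zeros of $\zeta$ are isolated, and therefore $W'\equiv0$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

From now on $u$ is complete. If $\Sigma$ is nonorientable, then $u$ is neither holomorphic nor antiholomorphic on $\hS$, because $\sigma$ exchanges the two conditions. In the K\"ahler cases it therefore suffices to prove that $u$ is holomorphic or antiholomorphic on $\hS$.

\subsection{The complex projective plane}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Normalize the holomorphic sectional curvature to be $4$, so that $\kappa=6$ and $s=24$. Suppose that $u$ is neither holomorphic nor antiholomorphic, and use the notation of Section~\ref{subsec:kahler}.

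{\bf Step 1.} \emph{Moving frames} (compare \cite{CW}). Let $\ell_0\subset\C^3$ be the pullback of the tautological line, so that $E=\Hom(\ell_0,\ell_0^\perp)$. Write
$$
K_\Phi=\Hom(\ell_0,\ell_+),\qquad\overline{K_\Psi}=\Hom(\ell_0,\ell_-).
$$
Then $\C^3=\ell_0\oplus\ell_+\oplus\ell_-$ orthogonally, and $\ell_0\otimes\ell_+\otimes\ell_-$ is trivial. Choose local unit sections $Z_j$ of $\ell_j$ with $\det(Z_0,Z_+,Z_-)=1$, and take $f,f'$ to be the maps $Z_0\mapsto Z_+$ and $Z_0\mapsto Z_-$. Differentiate the $Z_j$ as $\C^3$-valued functions. By \eqref{eq:tau},
$$
\bD Z_0\equiv2\phi Z_+,\qquad DZ_0\equiv2\bar\psi Z_-\pmod{\ell_0}.
$$
Since $K_\Phi$ is a holomorphic subbundle, $\langle DZ_+,Z_-\rangle=0$. Put $\gamma=\langle\bD Z_+,Z_-\rangle$.

For a constant vector $w\in\C^3$, let $w_j=\langle w,Z_j\rangle$ be its projection to $\ell_j$. Orthonormality of the frame gives the covariant derivatives
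\begin{equation}\label{eq:frames}
\begin{aligned}
Dw_0&=2\bar\phi\,w_+,& Dw_+&=\bar\gamma\,w_-,& Dw_-&=-2\bar\psi\,w_0,\\
\bD w_0&=2\psi\,w_-,& \bD w_+&=-2\phi\,w_0,& \bD w_-&=-\gamma\,w_+ .
\end{aligned}
\end{equation}
Below, $w$ and $w'$ run independently over an orthonormal basis of $\C^3$. Thus $\sum_ww_j\bar w_k=\delta_{jk}$. Applying \eqref{eq:laplace} to the unit sections $(w_+)_w$ and $(w_-)_w$, we find
$$
2k_{\ell_+}=4a-|\gamma|^2,\qquad 2k_{\ell_-}=|\gamma|^2-4b .
$$
By \eqref{eq:normals}, $T\otimes\cN'\cong\ell_+\otimes\ell_-^{-1}$. Hence
\begin{equation}\label{eq:Vprime}
V_{\cN'}=6-k_{\ell_+}+k_{\ell_-}=4+|\gamma|^2 .
\end{equation}

{\bf Step 2.} \emph{An estimate on $F=\ell_-$.} In Lemma~\ref{lem:kahler} take $\Theta=\mathcal O(1)$ and $\Theta'=\mathcal O(-2)$, which pull back to $\ell_0^{-1}$ and $\ell_0^2$. Define sections with values in $\C^3\oplus\C^9$ by
$$
X=\bigl((\bar w_0)_w,\;0\bigr),\qquad Y=\bigl(0,\;(w_0w_0')_{w,w'}\bigr).
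$$
They are orthonormal. By \eqref{eq:frames},
$$
\eta=2\bar\phi\bar\psi\,\bigl((\bar w_-)_w,\;(w_+w_0'+w_0w_+')_{w,w'}\bigr).
$$
This is orthogonal to $X$ and $Y$, and $|\eta|^2=12ab$. The bundle of the lemma is $F=K_\Psi^{-1}\otimes\ell_0=\ell_-$. We obtain
\begin{equation}\label{eq:cp-one}
\int|DS|^2\ge12\int ab\,|S|^2,\qquad S\in\Gamma_c(\ell_-).
\end{equation}

{\bf Step 3.} \emph{A weighted estimate on $F'=K\otimes\ell_-^{-1}$.} Fix $p\in\hS$ with $ab>0$ at $p$, and let $q\in\C^3$ be a unit vector representing $u(p)$. We have $\cN'\cong F'\otimes\ell_+$ and $\ell_+\cong\ell_-^{-1}\otimes\ell_0^{-1}$. So
$$
\xi=\bigl(q_+,\;(\bar q_-\bar w_0)_w\bigr)
$$
is a section of $\ell_+\otimes\C^4$. Its squared norm is
$$
\rho=|q_+|^2+|q_-|^2=\sin^2\dist_{\CP^2}(u,u(p))\le\dist(p,\cdot)^2 .
$$
By \eqref{eq:frames},
$$
D\xi=\bigl(\bar\gamma\,q_-,\;(-\bar\gamma\,\bar q_+\bar w_0+2\bar\psi\,\bar q_-\bar w_-)_w\bigr).
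$$
Therefore
$$
\langle D\xi,\xi\rangle=\bar\gamma\,q_-\bar q_+-\bar\gamma\,\bar q_+q_-=0,\qquad
|D\xi|^2=|\gamma|^2\rho+4b|q_-|^2 .
$$
At $\sigma x$ we may use the frame $(Z_0,Z_-,-Z_+)$. Then $\xi(\sigma x)=(q_-,(-\bar q_+\bar w_0)_w)$, which is orthogonal to $\xi(x)$. By \eqref{eq:Vprime},
$$
V_{\cN'}\rho-|D\xi|^2=4\rho-4b|q_-|^2\ge4a\rho .
$$
Lemma~\ref{lem:multiplier} now gives
\begin{equation}\label{eq:cp-two}
\int\rho|DS'|^2\ge4\int a\rho\,|S'|^2,\qquad S'\in\Gamma_c(K\otimes\ell_-^{-1}).
\end{equation}

Proposition~\ref{prop:duality} applies to \eqref{eq:cp-one} and \eqref{eq:cp-two}, and yields $a\rho\equiv0$. But $a\rho>0$ on a punctured neighborhood of $p$, since $u$ is an immersion. This is a contradiction.
\end{proof}

\subsection{Products of surfaces}
Let $M=M_1\times M_2$ be as in Theorem~\ref{thm:B}. Write the curvature of $M_j$ as $4r_j^2$, and put $r^2=r_1^2+r_2^2>0$. Thus $s=8r^2$. Let $H_j$ be the square root of $T^{1,0}M_j$.

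Fix a point $o=(o_1,o_2)\in M$. The bundle $H_j$ has sections $x_j,z_j$ such that $z_j(o_j)=0$ and
\begin{equation}\label{eq:xz}
|x_j|^2+r_j^2|z_j|^2=1,\qquad \nabla_vz_j=v_j\bar x_j,\qquad\nabla_vx_j=-r_j^2v_j\bar z_j .
\end{equation}
Here $v_j$ is the complex coordinate of the tangent vector $v$ in a unitary frame $f_j$ of $T^{1,0}M_j$, so $|v_j|=|v|$. The frame of $H_j$ is a square root of $f_j$. For $r_j=0$, take $x_j=1$ and let $z_j$ be the linear coordinate. For $r_j>0$ we have $M_j=\CP^1$ and $H_j=\mathcal O(1)$, and $(x_j,r_jz_j)$ are unitary homogeneous coordinates. Put
$$
\rho_o=|z_1|^2+|z_2|^2 .
$$
By \eqref{eq:xz}, $\rho_o\le\dist_M(o,\cdot)^2$.

\begin{lemma}\label{lem:product}
Suppose $u$ is neither $J$-holomorphic nor $J$-antiholomorphic, and let $F=K\otimes A^{-1}\otimes H_1\otimes H_2$. For $\rho=1$ and for $\rho=\rho_o$,
$$
\int\rho|DS|^2\ge4r^2\int ab\,\rho\,|S|^2,\qquad S\in\Gamma_c(F).
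$$
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:kahler} with $\Theta=H_1\otimes H_2$ and $\Theta'=\Theta^{-1}$. Since $B\cong A\otimes\Theta^{-2}$, its bundle $F$ is the one stated here. It suffices to find $X,Y$ as in that lemma with $|\eta|^2=4r^2ab\,\rho$.

Write $f=t_1f_1+t_2f_2$ and $f'=t_1'f_1+t_2'f_2$, with $(t_1',t_2')=(-\bar t_2,\bar t_1)$. By \eqref{eq:tau}, the complex-linear extension of $v\mapsto v_j$ takes the value $2\phi t_j$ on $e_1-ie_2$ and the value $2\bar\psi t_j'$ on $e_1+ie_2$. Hence
\begin{equation}\label{eq:Dxz}
\begin{aligned}
Dz_j&=2\bar\psi\,t_j'\,\bar x_j,& Dx_j&=-2r_j^2\bar\psi\,t_j'\,\bar z_j,\\
D\bar z_j&=2\bar\phi\,\bar t_j\,x_j,& D\bar x_j&=-2r_j^2\bar\phi\,\bar t_j\,z_j .
\end{aligned}
\end{equation}

\emph{The weight $\rho=1$.} The vectors $\mathbf x_j=(x_j,r_jz_j)$ and $\mathbf x_j^*=(-r_j\bar z_j,\bar x_j)$ are orthonormal. Put
$$
X=(\mathbf x_1\otimes\mathbf x_2,\,0),\qquad Y=(0,\,\overline{\mathbf x_1\otimes\mathbf x_2}).
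$$
By \eqref{eq:Dxz}, $D\mathbf x_j=2r_j\bar\psi\,t_j'\,\mathbf x_j^*$ and $D\overline{\mathbf x_j}=2r_j\bar\phi\,\bar t_j\,\overline{\mathbf x_j^*}$. So $\eta$ is orthogonal to $X$ and $Y$, and
$$
|\eta|^2=4ab\sum_jr_j^2\bigl(|t_j'|^2+|t_j|^2\bigr)=4r^2ab .
$$

\emph{The weight $\rho=\rho_o$.} Put
$$
X=(z_1x_2,\;x_1z_2,\;rz_1z_2,\;0),\qquad
Y=(\bar x_1\bar z_2,\;-\bar z_1\bar x_2,\;0,\;r\bar z_1\bar z_2).
$$
Then $\langle X,Y\rangle=0$, and $|X|^2=|Y|^2=\rho_o$ by \eqref{eq:xz}. From \eqref{eq:Dxz} we get $\eta=2\bar\phi\bar\psi\,(\eta_1,\eta_2,\eta_3,\eta_4)$, where
$$
\begin{aligned}
\eta_1&=-r^2\,\bar t_1z_1\bar z_2,&\eta_3&=r(\bar t_1z_1\bar x_2-\bar t_2\bar x_1z_2),\\
\eta_2&=r^2\,\bar t_2\bar z_1z_2,&\eta_4&=r(\bar t_1x_1\bar z_2+\bar t_2\bar z_1x_2).
\end{aligned}
$$
In the Hermitian product with $X$, the terms from $\eta_1$ and $\eta_2$ cancel those from $\eta_3$. In the product with $Y$ they cancel those from $\eta_4$. The mixed terms in $|\eta_3|^2$ and $|\eta_4|^2$ also cancel, so
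$$
\sum_i|\eta_i|^2=r^4|z_1z_2|^2+r^2\bigl(|z_1x_2|^2+|x_1z_2|^2\bigr)=r^2\rho_o .
$$
Thus $|\eta|^2=4r^2ab\,\rho_o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $u$ is neither holomorphic nor antiholomorphic for either of $J,J'$. Write $\phi',A',a',b'$ for the objects of Section~\ref{subsec:kahler} attached to $J'$. Passing from $J$ to $J'$ replaces $H_2$ by $H_2^{-1}$. So Lemma~\ref{lem:product} gives estimates on both
$$
F=K\otimes A^{-1}\otimes H_1\otimes H_2\qquad\text{and}\qquad F'=K\otimes A'^{-1}\otimes H_1\otimes H_2^{-1}.
$$

We claim that $F\otimes F'\cong K$. The projection $T\to u^*T^{1,0}M_1$ is a holomorphic section $\pi_1$ of $K\otimes H_1^2$, and $|\pi_1|^2=a|t_1|^2$. The number $a'$ is the squared norm of the component of $\tau$ in the span of $f_1$ and $\bar f_2$. Hence
$$
a'=a|t_1|^2+b|t_2'|^2=|t_1|^2 .
$$
So the nonzero holomorphic sections $\phi\phi'$ and $\pi_1$ have equal norms. Their quotient extends to a holomorphic section of unit length, which is an isomorphism $A\otimes A'\cong K\otimes H_1^2$. The claim follows.

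Choose $p$ where $ab$ and $a'b'$ are both positive, and put $o=u(p)$. Use Lemma~\ref{lem:product} on $F$ with weight $1$ and on $F'$ with weight $\rho_o$. Proposition~\ref{prop:duality} gives $a'b'\rho_o\equiv0$, which is false near $p$.
\end{proof}

\subsection{Conformally flat manifolds}
Let $M$ be simply connected and locally conformally flat. By Kuiper's theorem~\cite{Kuiper} there is a conformal immersion $\delta:M\to S^4\subset\R^5$. Write $g=\lambda^2\delta^*g_0$, with $g_0$ the unit round metric, and pull back the spin structure.

We recall the facts about spinors that we need; see \cite{AHS,BFGK}. One has $TM\otimes\C=\mathbb S^+\otimes\mathbb S^-$, where $\mathbb S^\pm$ are $SU(2)$-bundles of rank two. Each has a parallel antilinear isometry $j$ with $jt\perp t$, and $j\otimes j$ is complex conjugation. The isotropic vectors are the decomposable ones. Clifford multiplication by $n^+\otimes n^-$ maps $\mathbb S^+$ into $\C n^-$ and $\mathbb S^-$ into $\C n^+$.

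A \emph{twistor spinor} is a section $t$ of $\mathbb S^\pm$ with $\nabla_vt=v\cdot t'$ for some section $t'$ of $\mathbb S^\mp$ and all $v$. If $t$ is one, so is $jt$. The equation is conformally invariant, with $|t|^2$ scaling like a length. The parallel spinors of the flat metric $(1-\langle\cdot,q\rangle)^{-2}g_0$ on $S^4\setminus\{q\}$ extend smoothly to twistor spinors on $S^4$. So for each $q\in S^4$ and each chirality, $M$ has a twistor spinor with
\begin{equation}\label{eq:twistor}
|t|^2=\lambda\rho_q,\qquad\rho_q=1-\langle\delta,q\rangle .
\end{equation}

Along $u$ write $T=P^+\otimes P^-$, with lines $P^\pm\subset\mathbb S^\pm$, and let $L^\pm=(P^\pm)^\perp$. Then
$$
L^+\otimes L^-=\overline T\cong K,
$$
and the isotropic normal lines are $L^+\otimes P^-$ and $P^+\otimes L^-$. Since $T$ is a holomorphic subbundle, so are $P^+$ and $P^-$.

\begin{lemma}\label{lem:conformal}
For every $q\in S^4$ and each sign,
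\begin{equation}\label{eq:conformal}
\int\lambda\rho_q|DS|^2\ge\frac16\int s\,\lambda\rho_q|S|^2,\qquad S\in\Gamma_c(L^\pm).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $F=L^+$, with $G=P^-$ and $\cN=L^+\otimes P^-$. Choose unit sections $n$ of $P^-$ and $n'$ of $L^-$. Then $\langle Dn,n'\rangle=0$. Put $\beta=\langle\bD n,n'\rangle$.

We have $T\otimes\cN\cong(P^-)^2$. The Gauss equation for the holomorphic subbundle $P^-$ reads
$$
2k_{P^-}=2\langle iR^{\mathbb S^-}(e_1,e_2)n,n\rangle-|\beta|^2 .
$$
The curvature of $\mathbb S^+$ is trace free. So the first term on the right is the sum of the diagonal entries of $iR^M(e_1,e_2)$ on $T$ and on $\cN$. That sum is $\sec(e_1,e_2)\pm R^M(e_1,e_2,\nu_1,\nu_2)$. In a conformally flat four-manifold the last term vanishes, and $\sum\sec(e_i,\nu_j)=s/3$. Therefore
$$
V_\cN=\kappa-\sec(e_1,e_2)+|\beta|^2=\frac s6+|\beta|^2 .
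$$

Let $t\in\Gamma(\mathbb S^-)$ be as in \eqref{eq:twistor}, and put
$$
\xi=\bigl(\langle t,n\rangle,\langle jt,n\rangle\bigr),\qquad
\xi^*=\bigl(\langle t,n'\rangle,\langle jt,n'\rangle\bigr).
$$
These are the rows of $|t|$ times a unitary matrix. Hence they are orthogonal and $|\xi|^2=|\xi^*|^2=\lambda\rho_q$. The vector $e_1+ie_2$ spans $L^+\otimes L^-$, so the twistor equation shows that $Dt$ and $D(jt)$ lie in $L^-$. It follows that $D\xi=\bar\beta\,\xi^*$. Reversing the orientation exchanges $P^-$ and $L^-$, so $\xi(\sigma x)$ is a multiple of $\xi^*(x)$. Both conditions of Lemma~\ref{lem:multiplier} hold, and
$$
V_\cN|\xi|^2-|D\xi|^2=\frac s6\,\lambda\rho_q .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
\emph{(i)} Suppose $s(u(p))>0$ for some $p$, and let $q=\delta(u(p))$. Since the image of $u$ is relatively compact, $\lambda$ lies between two positive constants along $u$. Add the inequalities \eqref{eq:conformal} on $L^+$ for $q$ and $-q$. As $\rho_q+\rho_{-q}=2$, this gives \eqref{eq:one} with $W=cs$ for some $c>0$. Moreover $\lambda\rho_q\le C\dist(p,\cdot)^2$, so \eqref{eq:conformal} on $L^-$ has the form \eqref{eq:two}. Proposition~\ref{prop:duality} yields $s\rho_q\equiv0$ along $u$, which is false near $p$.

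\emph{(ii)} Normalize the sphere to have radius one, and let $y$ be the coordinate on $\R$. Then $s=6$, and $S^3\times\R$ is conformal to the twice punctured $S^4$ with $\lambda=\cosh y$. Thus $\lambda\ge1$ and $|\nabla\log\lambda|\le1$. Apply \eqref{eq:conformal} to $\lambda^{-1/2}S$. With norms taken in $L^2(\rho_q\,dA)$, we get
$$
\|S\|\le\bigl\|DS-\tfrac12S\,D\log\lambda\bigr\|\le\|DS\|+\tfrac12\|S\|.
$$
Hence $\int\rho_q|DS|^2\ge\frac14\int\rho_q|S|^2$ on both $L^+$ and $L^-$, for every $q$. Fix any $p$ and let $q=\delta(u(p))$. Adding the estimates on $L^+$ for $\pm q$ gives \eqref{eq:one} with $W=\frac14$. Since $\lambda\ge1$, we have $\rho_q\le\frac12\dist(p,\cdot)^2$. Proposition~\ref{prop:duality} gives $\rho_q\equiv0$ along $u$, a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Stable surfaces of hyperbolic type}
Let $C\subset\CP^2$ be a smooth curve of degree at least four. Every connected covering of $C$ is a complete holomorphic immersion, and hence is stable. The universal covering is conformally a disk, has exponential area growth, and has positive bottom of the spectrum. So Theorem~\ref{thm:A} cannot be reduced to the parabolic case by first bounding the growth of a stable surface.

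\subsection{Scalar cutoffs do not suffice}
In the unit $S^4$, multiply the normal projections of the constant vectors of $\R^5$ by a function $\varphi\in C_c^\infty(\Sigma)$, and sum the second variations. Stability then gives
\begin{equation}\label{eq:scalar}
\int_\Sigma|\nabla\varphi|^2\ge2\int_\Sigma\varphi^2 .
\end{equation}
This is all that the argument of \cite{Simons} yields on a noncompact surface.

Alarc\'on--Forstneri\v c--L\'arusson~\cite{AFL} proved that a compact bordered superminimal surface in $S^4$ can be uniformly approximated by complete ones. In particular, each ball $B_\varepsilon(q)\subset S^4$ contains a complete minimal disk $u$. On it the function $h=\langle u,q\rangle-\cos2\varepsilon$ is positive, and
$$
-\Delta h=2\langle u,q\rangle\ge\frac{2\cos\varepsilon}{1-\cos2\varepsilon}\,h .
$$
So for small $\varepsilon$ these disks satisfy \eqref{eq:scalar} with an arbitrarily large constant in place of $2$. By Theorem~\ref{thm:C} they are nevertheless unstable.

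\subsection{The hypotheses of Theorem~\ref{thm:C}}
The product $H^2\times S^2$ of surfaces of curvature $-1$ and $1$ is simply connected, conformally flat and scalar flat. Its slices $\{x\}\times S^2$ are complex, and hence stable. So the alternative $s\circ u\equiv0$ occurs.

Simple connectivity is also needed. A normal field on the totally geodesic $\RP^2\subset\RP^4$ is a pair of odd functions on $S^2$. Each such function satisfies \eqref{eq:scalar}, so $\RP^2$ is stable.

\subsection{Free boundary}\label{subsec:free}
Let $\Gamma$ be a great circle in the unit $S^2$, and let $(y_1,y_2)$ be coordinates on $\R^2$. For $0<d\le\pi$ consider
$$
L=\Gamma\times\{y_2\in\{0,d\}\},\qquad\Sigma=\Gamma\times\{y_1=0,\ 0\le y_2\le d\}
$$
in $S^2\times\R^2$. Both are totally geodesic and Lagrangian for $J$ and $J'$, and the annulus $\Sigma$ meets $L$ orthogonally. Let $\nu$ be the unit normal of $\Gamma$ in $S^2$. A normal field $\varphi_1\nu+\varphi_2\partial_{y_1}$ is admissible exactly when $\varphi_1=0$ on $\partial\Sigma$. Its second variation is
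$$
\int_\Sigma|\nabla\varphi_1|^2-\varphi_1^2+|\nabla\varphi_2|^2\ge0 .
$$
Thus Theorem~\ref{thm:B} does not extend as stated to free boundary on a minimal Lagrangian surface. We do not know whether Theorem~\ref{thm:A} extends to free boundary on $\RP^2$ or on the Clifford torus.

\end{document}
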